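# Square-tiled surfaces with exactly $N$ squares and prescribed horizontal and vertical foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arana-Herrera counted, with a power saving, the square-tiled surfaces in a stratum that have prescribed horizontal and vertical multicurves and *at most* $L$ squares. We obtain a power-saving asymptotic for *exactly* $N$ squares in every stratum, and every arithmetic affine invariant submanifold, of rank at least two. The error is uniform in the multicurves, and the main term contains an arithmetic factor. As an application we count meanders with exactly $2N$ crossings and a given number of minimal arcs.

## 1. Introduction

Let $\mathcal Q$ be a connected component of a stratum of quadratic differentials, of complex dimension $h$, and let $\gamma_1,\gamma_2$ be integral multicurves. Let $s(N)$ be the number of square-tiled surfaces in $\mathcal Q$ with exactly $N$ squares, vertical core multicurve of type $\gamma_1$ and horizontal core multicurve of type $\gamma_2$.

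**Known results.** Following Mirzakhani's count of simple closed geodesics, asymptotics for $\sum_{N\le L}s(N)$ were proved by Delecroix, Goujard, Zograf and Zorich [DGZZ1, DGZZ2] and by Arana-Herrera [AH1]. The best result I know is that of Arana-Herrera [AH2], which builds on Eskin, Mirzakhani and Mohammadi [EMM2]:
$$\sum_{N\le L}s(N)=c\,L^h+O_{\gamma_1,\gamma_2,\mathcal Q}(L^{h-\kappa}).\tag{1.1}$$
This determines the average of $s(N)$ only over intervals longer than $N^{1-\kappa}$. We determine $s(N)$ itself.

**New results.** The *rank* $r$ of $\mathcal Q$ is the genus $g$ if $\mathcal Q$ consists of squares of Abelian differentials. Otherwise $2r$ is $2g-2$ plus the number of singularities of odd order. Thus $r\ge2$ except for flat tori, $\mathcal Q(-1^4)$, $\mathcal Q(2,-1^2)$ and $\mathcal Q(2,2)$, possibly with marked points. The letter $\ell$ always denotes a prime.

**Theorem A.** *Suppose $r\ge2$. There is $\kappa=\kappa(\mathcal Q)>0$ such that, for all $\gamma_1,\gamma_2$, there is a periodic function $\mathfrak c:\mathbb Z\to[0,\infty)$ with*
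$$s(N)=\mathfrak c(N)\prod_{\ell\mid N}\bigl(1-\ell^{1-2r}\bigr)\,N^{h-1}+O_{\mathcal Q}(N^{h-1-\kappa}).$$
*The implied constant does not depend on $\gamma_1,\gamma_2$. If $\mathfrak c(N)=0$, then $s(N)=0$.*

Summing over $N$ recovers (1.1). The theorem also shows that, for large $N$, the existence of such a surface depends only on a congruence condition on $N$.

Let $M_p(N)$ be the number of closed meanders with exactly $2N$ crossings and exactly $p$ bigons on the sphere. The bigons are the minimal arcs, together with the maximal arc if there is one. Theorem 1.1 of [DGZZ1] gives
$$\sum_{N\le L}M_p(N)\sim \frac{C_pL^{2p-5}}{2p-5},\qquad C_p=\frac{2}{p!\,(p-4)!}\Bigl(\frac2{\pi^2}\Bigr)^{p-3}\binom{2p-4}{p-2}^2.\tag{1.2}$$
The formula obtained by differentiating (1.2) is false. The correct one is the following.

**Corollary B.** *For $p\ge5$ there is $\kappa>0$ with*
$$M_p(N)=C_p\bigl(1+(-1)^N\varepsilon_p\bigr)\prod_{\ell\ne2}\frac{1-\mathbf 1_{\ell\mid N}\,\ell^{7-2p}}{1-\ell^{6-2p}}\;N^{2p-6}+O_p(N^{2p-6-\kappa}),$$
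*where $\binom{2p-4}{p-2}^2\varepsilon_p$ is the coefficient of $s^2t^2$ in*
$$(1+s+t-st)^p\,(1+s^{-1}+t^{-1}-s^{-1}t^{-1})^{p-4}.$$

For example, $M_5(N)\sim c\,N^4\prod_{2\ne\ell\mid N}(1-\ell^{-3})$, with $c=1/3$ for odd $N$ and $c=2/9$ for even $N$.

Both statements follow from Theorem C in §2. That theorem allows arithmetic affine invariant submanifolds and arbitrary bounded functions of the two foliations. It also gives (1.1), with a uniform error, in every rank. I make no single-area claim in rank one, and $\kappa$ is not explicit.

**Method.** In period coordinates $(x,y)$, the vertical type depends only on $x$ and the horizontal type only on $y$, as exploited in [DGZZ1]. The area is a bilinear form in $(x,y)$, and we detect its value by the circle method. The minor arcs are bounded for arbitrary functions of $x$ and $y$.

The major arcs require equidistribution of multicurves in residue classes to moduli as large as a power of $N$. For this we prove a uniform spectral gap for congruence covers (Theorem D). Magee [Ma] proved such a gap for Abelian strata and moduli prime to a fixed integer, using symbolic dynamics. We need quadratic strata and all moduli, and give a different proof.

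## 2. Setting and the general theorem

Let $\mathcal M$ be a component of a stratum or, more generally, an affine invariant submanifold defined over $\mathbb Q$. Marked points are allowed and the area is not normalized. A stratum of squares is replaced by the Abelian stratum above it. Other quadratic differentials are represented by their orientation double covers, with all preimages of singularities marked; "area" still means the area downstairs.

We use the following standard structure.

- $\mathcal M=\widetilde{\mathcal M}/\Gamma$, where $\widetilde{\mathcal M}$ is a connected manifold of marked translation surfaces and $\Gamma$ is a group of mapping classes. The action of $\Gamma$ is proper and commutes with $GL_2^+(\mathbb R)$.
- The period map $z=(x,y):\widetilde{\mathcal M}\to V\times V$ is a local diffeomorphism, equivariant for both groups. Here $V$ is a real vector space of dimension $h$.
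- There is a $\Gamma$-invariant lattice $V_{\mathbb Z}\subset V$. The square-tiled surfaces are the points with $x,y\in V_{\mathbb Z}$.
- The area is $A=\omega(x,y)$, where $\omega$ is a $\Gamma$-invariant alternating form of rank $n=2r$, integral on $V_{\mathbb Z}$.

Put $W=V_{\mathbb Z}/(V_{\mathbb Z}\cap\ker\omega)$, and write $x\mapsto\bar x$ for the projection. Identify $V_{\mathbb Z}$ with $\mathbb Z^h$ so that $\bar x$ consists of the first $n$ coordinates. Then $\omega(x,y)=\bar x\cdot J\bar y$ for a nonsingular integer matrix $J$.

Let $\operatorname{vol}\mathcal M$ be the volume of $\{A\le1\}\subset\mathcal M$ for $dz=dx\,dy$. Let $\mu$ be the induced probability measure on $\mathcal M^1=\{A=1\}$.

A *horizontal observable* is a $\Gamma$-invariant, locally constant function $b$ on $y^{-1}(V_{\mathbb Z})\subset\widetilde{\mathcal M}$ with $|b|\le1$. The components of $y^{-1}(V_{\mathbb Z})$ are called *leaves*. Nearby surfaces in a leaf are related by piecewise affine maps that preserve the horizontal measured foliation. Hence the indicator of any set of horizontal multicurve types, or of cylinder diagrams, is an observable. Put
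$$\operatorname{vol}(b)=\int b\,dx,$$
integrated over the part of $y^{-1}(V_{\mathbb Z})/\Gamma$ where $A\le1$. *Vertical observables* $a$ are defined symmetrically. Set
$$\mathcal N_{a,b}(N)=\sum_{z\in\mathcal M\text{ square-tiled},\ A(z)=N}\frac{a(z)b(z)}{|\operatorname{Aut}z|}.$$

In §5 we show that $b$ has a mean value $b_q(w)$ on each residue class $\bar y\equiv w\in W/qW$, and likewise for $a$. Write $e(t)=e^{2\pi it}$, and let $c_q(m)=\sum_{k\in(\mathbb Z/q)^\times}e(km/q)$ be the Ramanujan sum. Define
$$\mathfrak s_q(N)=q^{-2n}\sum_{v,w\in W/qW}a_q(v)b_q(w)\,c_q(\omega(v,w)-N),\qquad \mathfrak S_{a,b}(N)=\sum_{q\ge1}\mathfrak s_q(N).$$

**Theorem C.** *There is $\kappa>0$ such that the following hold for all vertical observables $a$ and horizontal observables $b$. The exponent and the implied constants depend only on $\mathcal M$.*

1. *If $r\ge2$, then $\mathfrak S_{a,b}(N)$ converges absolutely and*
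$$\mathcal N_{a,b}(N)=h\operatorname{vol}\mathcal M\cdot\mathfrak S_{a,b}(N)\,N^{h-1}+O(N^{h-1-\kappa}).$$
2. *In every rank,*
$$\sum_{N\le L}\mathcal N_{a,b}(N)=\frac{\operatorname{vol}(a)\operatorname{vol}(b)}{\operatorname{vol}\mathcal M}L^h+O(L^{h-\kappa}).$$

To prove this, we intersect $\Gamma$ with a torsion-free subgroup of finite index in the mapping class group. This multiplies counts and main terms by the same number. So, until Theorem C is proved, $\Gamma$ acts freely.

### Results used

Write $G=SL_2(\mathbb R)$ and let $k_\theta$ be the rotations. Put
$$g_t(x,y)=(e^tx,e^{-t}y),\qquad u_s(x,y)=(x+sy,y),\qquad d_\lambda(x,y)=(\lambda x,y).$$
We measure tangent vectors by the continuous, $\Gamma$-invariant norm of [AGY],
$$\|w\|_z=\sup_\sigma|w(\sigma)|/|z(\sigma)|,$$
where $\sigma$ runs over saddle connections. By this formula, $g\in GL_2^+(\mathbb R)$ distorts the norm by at most $\|g\|\|g^{-1}\|$. Also, for $t\ge0$, $g_t$ does not expand vectors $(0,v)$ and $g_{-t}$ does not expand vectors $(v,0)$.

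**(F1)** The representation of $G$ on the space $L^2_0(\mu)$ of mean-zero functions has no almost invariant vectors (Avila–Gouëzel [AG]).

**(F2)** There is a smooth $g_t$-invariant splitting $T\mathcal M^1=E^+\oplus E^0\oplus E^-$, where
$$E^+=\{(v,0):\omega(v,y)=0\},\quad E^0=\mathbb R(x,-y),\quad E^-=\{(0,v):\omega(x,v)=0\}.$$
The Lyapunov exponents for $\mu$ are positive on $E^+$ and negative on $E^-$ (Forni [Fo]).

**(F3)** The image of $\Gamma$ in $Sp(W)$ is Zariski dense (Filip [Fi, Cor. 1.7]). By strong approximation [We], its closure $\bar\Gamma$ in $Sp(W\otimes\widehat{\mathbb Z})$ is therefore open. By He–de Saxcé [HS, Théorème 1], $\Gamma$ has no almost invariant vectors in $L_0^2(\bar\Gamma)$.

**(F4)** There is a locally bounded, rotation-invariant function $H:\mathcal M^1\to[1,\infty)$ with relatively compact sublevel sets, such that $H(gz)\ll\|g\|^{O(1)}H(z)$ and
$$\frac1{2\pi}\int_0^{2\pi}H(g_tk_\theta z)\,d\theta\le\tfrac12H(z)+c_0\qquad(t\ge t_0).$$
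This is due to Eskin–Masur and Athreya; see [EMM1, Prop. 2.13] and [AG, §6]. We extend $H$ to $\mathcal M$ by scale invariance.

Below, $C$ denotes a constant depending only on $\mathcal M$, which may change at each occurrence.

## 3. A uniform spectral gap

The next proposition is an analogue of the Brooks–Burger transfer principle [Br, Bu]. The difficulty is that $G$-orbits have positive codimension, so almost invariance gives no direct control transverse to them. We obtain that control from defect measures in the sense of Gérard [Gé] and Tartar. The argument is modelled on the classical proof of relative property (T) for $SL_2(\mathbb R)\ltimes\mathbb R^2$.

**Proposition 3.1.** *Let $\sigma_j:\Gamma\to U(\mathcal E_j)$ be finite-dimensional unitary representations. Let $f_j:\widetilde{\mathcal M}^1\to\mathcal E_j$ be equivariant, with $\|f_j\|_{L^2(\mu)}=1$. Suppose that $\|f_j\circ g-f_j\|\to0$ uniformly on compact subsets of $G$. Then there are unit vectors $e_j\in\mathcal E_j$ with $|\sigma_j(\gamma)e_j-e_j|\to0$ for every $\gamma\in\Gamma$.*

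*Proof.* The functions $|f_j|$ are almost invariant, so $|f_j|\to1$ in $L^2$ by (F1). After a change that tends to zero in $L^2$, we may assume $|f_j|\equiv1$. Extend $f_j$ to $\widetilde{\mathcal M}$ by scale invariance.

We first show that, for every period chart $U\subset\mathbb R^{2h}$ and every $\phi\in C_c^\infty(U)$,
$$\lim_{T\to\infty}\ \sup_j\int_{|\zeta|>T}|\widehat{\phi f_j}(\zeta)|^2\,d\zeta=0.\tag{3.1}$$

*Step 1: the defect measure.* Compactify frequency space by the sphere at infinity $\mathbb S$, and fix a free ultrafilter on the indices $j$. Take the weak limit of the measures $\langle\widehat{\phi f_j},\widehat{\psi f_j}\rangle\,d\zeta$ along the ultrafilter, and let $m_{\phi,\psi}$ be its restriction to $\mathbb S$. To prove (3.1), it suffices to show $m_{\phi,\phi}=0$ for every ultrafilter.

We have $\|m_{\phi,\psi}\|\le\|\phi\|_2\|\psi\|_2$ and $m_{\phi,\phi}\ge0$. Multiplying $\phi$ and $\psi$ by the same character translates frequency space, and translations fix $\mathbb S$ pointwise. So, for $\vartheta\in C(\mathbb S)$, the form $m_{\phi,\psi}(\vartheta)$ defines a bounded operator on $L^2(U)$ commuting with multiplication by every character. Such an operator is multiplication by a function. Hence
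$$m_{\phi,\psi}=\int\phi(z)\overline{\psi(z)}\,m_z\,dz$$
for a measurable family of positive measures $m_z$ on $\mathbb S$, each of mass at most one.

Regard $m_z$ as a measure on the rays of $T_z^*\widetilde{\mathcal M}$. The groups $\Gamma$ and $GL_2^+(\mathbb R)$ act linearly in charts. The first changes $f_j$ by constant unitary operators, and the second changes it by $o(1)$ in $L^2_{\rm loc}$. So the family $m_z$ is equivariant under both. It therefore defines a finite $G$-invariant measure $m=\int m_z\,d\mu(z)$ on the bundle of rays of $T^*\mathcal M$ over $\mathcal M^1$.

Scale invariance gives $\sum_i\partial_i(z_i\phi f_j)=\operatorname{div}(\phi z)f_j$. Thus $\sum_i\zeta_i\widehat{z_i\phi f_j}$ is bounded in $L^2$. After division by $(1+|\zeta|^2)^{1/2}$, it has no limiting mass on $\mathbb S$. This says that
$$\int|\phi(z)|^2\int_{\mathbb S}(\zeta\cdot z)^2\,dm_z(\zeta)\,dz=0.$$
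So $m$ is carried by covectors that annihilate the radial direction, that is, by $T^*\mathcal M^1$.

*Step 2: $m=0$.* The splitting dual to (F2) is
$$F^+=\{(\xi,0):\xi(x)=0\},\quad F^0=\mathbb R\bigl(\omega(\cdot,y),-\omega(x,\cdot)\bigr),\quad F^-=\{(0,\eta):\eta(y)=0\}.$$
Its exponents are negative, zero and positive respectively. Over almost every base point, if a covector has two nonzero components, the ratio of their norms tends to $0$ or $\infty$ under $g_t$. Its ray is then not recurrent. By Poincaré recurrence, $m$ is carried by the set $Z$ of rays in $F^+\cup F^0\cup F^-$.

Write $(x',y')$ and $(\xi',\eta')$ for the images of a point and a covector under $k_{\pi/4}$.

- If the covector lies in $F^\pm$, then $\xi',\eta'$ are nonzero and proportional. So the image is not in $Z$.
- If it is the displayed generator of $F^0$, then $\xi',\eta'$ are independent and $\xi'(y')=\frac12(\xi-\eta)(x+y)=1$. Elements of $F^0$ at $(x',y')$ satisfy $\xi'(y')=0$, so again the image is not in $Z$.

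Thus $k_{\pi/4}Z\cap Z=\emptyset$. Invariance forces $m=0$, which proves (3.1).

*Step 3: a Hopf argument.* Fix $\epsilon>0$. By (3.1), there are smooth equivariant maps $f_j'$ on $\widetilde{\mathcal M}^1$ with
$$\|f_j-f_j'\|\le\epsilon,\qquad D:=\sup_j\|df'_j\|_\infty<\infty.$$
To construct them, take a finite partition of unity on a large compact part of $\{1\le A\le2\}$. Convolve each piece of $f_j$, in its chart, with a mollifier independent of $j$. Then average over scalings.

Let $Y$ be a smooth, compactly supported vector field on $\widetilde{\mathcal M}^1$ tangent to $E^-$. Integration by parts gives
$$\Bigl|\int f_j\operatorname{div}Y\,d\mu\Bigr|\le C_Y\bigl(\|f_j-f_j\circ g_t\|+\epsilon\bigr)+D\int\|(g_t)_*Y\|\,d\mu.$$
The last integral tends to zero as $t\to\infty$, by (F2), non-expansion and dominated convergence. Let $j\to\infty$, then $t\to\infty$, then $\epsilon\to0$. We obtain
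$$\int f_j\operatorname{div}Y\,d\mu\to0.\tag{3.2}$$
Reversing time gives (3.2) for $Y$ tangent to $E^+$. If $Y=\phi\cdot(x,-y)$, then $\operatorname{div}Y$ is the uniform limit of $(\phi\circ g_t-\phi)/t$ as $t\to0$, and (3.2) follows from almost invariance. So (3.2) holds for all compactly supported $Y$.

Since $\widetilde{\mathcal M}^1$ is connected, every test function of integral zero is the divergence of a compactly supported field. Fix a test function $\phi_0$ of integral one and put $e_j=\int\phi_0f_j\,d\mu$. Then, for every test function $\phi$,
$$\int\phi f_j\,d\mu-\Bigl(\int\phi\,d\mu\Bigr)e_j\to0.$$
Taking $\phi=\phi_0\circ\gamma^{-1}$ gives $\sigma_j(\gamma)e_j-e_j\to0$.

Suppose $e_j\to0$ along a subsequence. Then, in every chart, $\widehat{\phi f_j}\to0$ pointwise and boundedly along it. By (3.1), $\|\phi f_j\|_2\to0$, contradicting $|f_j|\equiv1$. Hence $\liminf|e_j|>0$, and we normalize. ∎

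Let $\Gamma(q)$ be the kernel of the action of $\Gamma$ on $W/qW$. Put $\mathcal M_q=\widetilde{\mathcal M}/\Gamma(q)$. This is a connected cover of $\mathcal M$ of degree at most $q^{n^2}$.

**Theorem D.** *There is $\tau\in(0,1)$ such that, uniformly in $q\ge1$, every $f\in C^1_c(\mathcal M_q^1)$ of mean zero satisfies*
$$|\langle f\circ g,f\rangle|\ll\|g\|^{-\tau}\bigl(\|f\|_2+\|\partial_\theta f\|_2\bigr)^2\qquad(g\in G).$$
*Here $\partial_\theta$ is the derivative along rotations.*

*Proof.* The space $L^2_0(\mathcal M^1_q)$ is the sum of $L_0^2(\mathcal M^1)$ and the space of equivariant maps into $L_0^2(\Gamma/\Gamma(q))\subset L^2_0(\bar\Gamma)$. By (F1), (F3) and Proposition 3.1, the completed union of the spaces $L_0^2(\mathcal M_q^1)$ has no almost $G$-invariant vectors. The stated decay is the standard bound for a unitary representation of $SL_2(\mathbb R)$ with a spectral gap [Ra]. ∎

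## 4. Charts and the cusp

For $R\ge2$ put $\Omega_R=\{R^{-1}\le A\le R,\ H\le R\}\subset\mathcal M$. A compactly supported $C^1$ function on a cover of $\mathcal M$ is *$R$-tame* if it vanishes outside the preimage of $\Omega_R$, and it and its differential are bounded by $R$.

An *$R$-box* is an open set $B\subset\widetilde{\mathcal M}$ with three properties:

- it projects injectively into $\Omega_R$;
- the period map identifies it with a coordinate cube $U\times U'\subset[-R,R]^{2h}$ of side at least $1/R$;
- on $B$, the norm $\|\cdot\|_z$ and the Euclidean norm differ by a factor of at most $R$.

**Lemma 4.1.**

(a) *There are at most $R^C$ functions $\chi_i\ge0$ on $\mathcal M$, each $R^C$-tame and supported in an $R^C$-box, with $\sum\chi_i\le1$ everywhere and $\sum\chi_i=1$ on $\Omega_R$.*

(b) *Let $\Phi$ be $R$-tame and supported in an $R$-box, and let $T\ge R$. Then $\Phi$ is uniformly within $1/T$ of a sum of at most $T^C$ products $\phi(x)\psi(y)$ supported in the box, with $\|\phi\|_{C^1},\|\psi\|_{C^1}\le T^C$.*

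(c) *We have $\mu(H>R)\ll1/R$. For every $N$, the proportion of square-tiled surfaces of area $N$ with $H>R$ is $O(1/R)$.*

*Proof.* (a) If $H(z)>4c_0$, then by (F4) some $g_{t_0}k_\theta$ multiplies $H(z)$ by at most $3/4$. Iterating, every point of $\Omega_R$ has a lift $gz_0$, with $z_0$ in a fixed compact subset of $\widetilde{\mathcal M}$ and $\|g^{\pm1}\|\le R^C$.

Each such $z_0$ is the centre of a chart of fixed size that injects into $\mathcal M$. The image of that chart under $g$ contains an $R^C$-box centred at $gz_0$. Let $(g,z_0)$ run through an $R^{-C'}$-net, with $C'$ large. The middle thirds of the resulting $R^{O(1)}$ boxes cover $\Omega_R$. Choose bump functions $0\le\rho_i\le1$ in the boxes, equal to one on the middle thirds, and put $\chi_i=\rho_i\prod_{k<i}(1-\rho_k)$.

(b) Use a product partition of unity of mesh $T^{-C'}$, and replace $\Phi$ on each piece by one of its values there. Discard the pieces that meet the boundary of the box, on which $\Phi$ is already small.

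(c) Let $\nu$ be a $G$-invariant probability measure on $\mathcal M^1$. Let $\mathcal A$ be the averaging operator of (F4) at time $t_0$. For every $T$ and $k$,
$$\int\min(H,T)\,d\nu=\int\mathcal A^k\min(H,T)\,d\nu\le\int\min(2^{-k}H+2c_0,T)\,d\nu.$$
Letting $k\to\infty$ and then $T\to\infty$ gives $\int H\,d\nu\le2c_0$. This applies to $\mu$.

The square-tiled surfaces of area $N$ form a finite $SL_2(\mathbb Z)$-invariant set. Rescale them to area one and translate them by a fundamental domain for $G/SL_2(\mathbb Z)$. This gives a $G$-invariant probability measure. Restricting to a fixed compact part of the fundamental domain shows that the average of $H$ over the finite set is $O(1)$. Markov's inequality gives both claims. ∎

## 5. Equidistribution in residue classes

Let $b$ be a horizontal observable for the group $\Gamma(q)$. For $P\ge1$ define a measure on $\mathcal M_q$ by
$$\Lambda_P^b(\Phi)=P^{-2h}\int_{y^{-1}(V_{\mathbb Z})/\Gamma(q)}\Phi(z/P)\,b(z)\,dx.$$
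On the dilate $PB$ of a box, $b$ is a function of $y$ alone. So, for $\Phi$ supported in $B$,
$$\Lambda_P^b(\Phi)=P^{-h}\sum_{y\in\mathbb Z^h}b(y)\int\Phi(x,y/P)\,dx.$$
The maps $u_s$ and $d_\lambda$ preserve each leaf. Hence
$$\Lambda_P^b(\Phi\circ u_s)=\Lambda_P^b(\Phi),\qquad\Lambda_P^b(\Phi\circ d_\lambda)=\lambda^{-h}\Lambda_P^b(\Phi).\tag{5.1}$$
Also $|\Lambda_P^b|\le\Lambda_P^1$, where $1$ is the constant observable. Lemma 4.1(a) and Riemann summation give, for $R$-tame $\Phi$,
$$\Lambda_P^1(\Phi)=\int\Phi\,dz+O\bigl((qR)^C/P\bigr).\tag{5.2}$$

**Proposition 5.1.** *There is $\kappa_1=\kappa_1(\mathcal M)>0$ with the following property. For every $q$ and $b$ there is a number $\langle b\rangle$ such that, for all $R$-tame $\Phi$ on $\mathcal M_q$,*
$$\Lambda_P^b(\Phi)=\langle b\rangle\int\Phi\,dz+O\bigl((qR)^CP^{-\kappa_1}\bigr).$$

The proof makes the invariance argument of [DGZZ1] effective, by averaging and Cauchy–Schwarz as in Venkatesh [Ve].

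*Proof.* Suppose first that $\int\Phi\,dz=0$. Fix $\chi\in C_c^\infty(1,2)$ with $\int\chi(t)\,dt/t=1$, and put
$$F(z)=\chi(A(z))\int_0^\infty\Phi(d_\lambda z)\,\lambda^{h-1}\,d\lambda.$$
This function is $R^C$-tame. For any measure $\Lambda$ satisfying the second identity of (5.1), and any continuous $\vartheta$, a change of variables gives
$$\Lambda\bigl(F\cdot\vartheta(A)\bigr)=\Lambda(\Phi)\int\chi(t)\vartheta(t)\,dt/t.$$
Taking $\Lambda=\Lambda_P^b$ gives $\Lambda_P^b(F)=\Lambda_P^b(\Phi)$. Taking $\Lambda=dz$ shows that $F$ has mean zero on every level set of $A$.

For $T\ge1$ put $F_T=T^{-1}\int_0^TF\circ u_s\,ds$. It is $(RT)^C$-tame, and $\Lambda_P^b(F_T)=\Lambda_P^b(\Phi)$. Theorem D, applied on each level set, gives
$$\int|F_T|^2\,dz\le(qR)^CT^{-\tau}.$$
By Lemma 4.1(a), there is an $(RT)^C$-tame function $\rho$ with $0\le\rho\le\mathbf 1_{A\le3}$ and $\rho F_T=F_T$. Its integral is $O(q^{n^2})$. By Cauchy–Schwarz and (5.2),
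$$|\Lambda_P^b(\Phi)|^2\le\Lambda^1_P(\rho)\,\Lambda_P^1(|F_T|^2)\le(qR)^C\Bigl(1+\frac{T^C}P\Bigr)\Bigl(T^{-\tau}+\frac{T^C}P\Bigr).$$
Taking $T$ to be a small power of $P$ settles the case of mean zero.

Now let $\Phi_0$ be the pullback of a fixed bump function on $\mathcal M$, normalized to have integral one. For $1\le\lambda\le2$, apply the mean-zero case to $\lambda^{-2h}\Phi_0(z/\lambda)-\Phi_0(z)$. This gives
$$\Lambda^b_{\lambda P}(\Phi_0)-\Lambda_P^b(\Phi_0)\ll q^CP^{-\kappa_1}.$$
Summing dyadically, $\Lambda_P^b(\Phi_0)$ converges at this rate to a limit $\langle b\rangle$. For general $\Phi$, apply the mean-zero case to $\Phi-(\int\Phi\,dz)\Phi_0$. ∎

Return to a $\Gamma$-invariant $b$. For $w\in W/qW$ define $b_q(w)=q^n\langle b\,\mathbf 1_{\bar y\equiv w}\rangle$. Let $U\times U'$ be an $R$-box, and let $\psi\in C_c^1(U')$ with $\|\psi\|_{C^1}\le R$. Proposition 5.1 gives
$$P^{-h}\sum_{\bar y\equiv w\ (q)}b(y)\psi(y/P)=q^{-n}b_q(w)\int\psi+O\bigl((qR)^CP^{-\kappa_1}\bigr).\tag{5.3}$$
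Every point of $\widetilde{\mathcal M}$ lies in some box. So (5.3) shows that:

- $|b_q|\le1$;
- $b_q$ is invariant under every mapping class that preserves $\widetilde{\mathcal M}$ and $b$;
- for $q\mid m$, $b_q$ is the average of $b_m$ over the fibres of $W/mW\to W/qW$.

All of this holds equally for vertical observables.

**Corollary 5.2.** *There is $\kappa_2>0$ with the following property. Let $\Phi$ be $R$-tame and supported in an $R$-box, and let $f:(W/qW)^2\to\mathbb C$ satisfy $|f|\le q$. Then*
$$P^{-2h}\sum_{x,y}a(x)b(y)f(\bar x,\bar y)\,\Phi\Bigl(\frac xP,\frac yP\Bigr)=q^{-2n}\sum_{v,w}a_q(v)b_q(w)f(v,w)\int\Phi\,dz+O\bigl((qR)^CP^{-\kappa_2}\bigr).$$

*Proof.* For a product $\phi(x)\psi(y)$, multiply (5.3) by its vertical analogue and sum over residue classes. In general, Lemma 4.1(b) gives an error $O(R^C/T+(qT)^CP^{-\kappa_1})$. Take $T=RP^\eta$ with $\eta$ small. ∎

**Lemma 5.3.** *We have $\langle b\rangle=\operatorname{vol}(b)/\operatorname{vol}\mathcal M$. In particular, $\langle b\rangle>0$ if $b\ge0$ and $b\ne0$.*

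*Proof.* By linearity assume $b\ge0$. Let $\nu$ be the restriction of $\Lambda_1^b$ to $\{A<1\}$; its mass is $\operatorname{vol}(b)$. By (5.1), $(g_t)_*\Lambda_1^b=\Lambda^b_{e^t}$. So $(g_t)_*\nu\to\langle b\rangle\,dz$ vaguely on $\{A<1\}$, and $\langle b\rangle\operatorname{vol}\mathcal M\le\operatorname{vol}(b)$.

Conversely, let $K\subset\{A<1\}$ be compact. Then $\nu\ge\nu_K:=\int_0^1(u_s)_*(\nu|_K)\,ds$. Write $u_s$ as a bounded lower triangular matrix times a rotation by $-\arctan s$. The lower triangular factor stays bounded under conjugation by $g_t$ for $t\ge0$. Hence (F4) bounds $\int H\circ g_t\,d\nu_K$ uniformly in $t\ge t_0$. The measures $(g_t)_*\nu_K$ are therefore tight, and $\langle b\rangle\operatorname{vol}\mathcal M\ge\nu(K)$. Let $K$ exhaust $\{A<1\}$. ∎

## 6. The circle method

**Lemma 6.1.**

(a) *The matrix $\bigl(c_q(v\cdot w-N)\bigr)_{v,w\in(\mathbb Z/q)^n}$ has operator norm at most $q^{(n+1)/2}(q,N)^{1/2}$.*

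(b) *Let $q\le T$ and $\beta\in\mathbb R$. Let $\alpha,\alpha'$ be functions on $\mathbb Z^n\cap[-T,T]^n$ bounded by one. Then*
$$\sum_{v,w}\alpha(v)\alpha'(w)\,c_q(v\cdot w-N)\,e(\beta\,v\cdot w)\ll \frac{T^{2n}\,(q,N)^{1/2}\,(1+qT|\beta|)^C}{q^{(n-1)/2}\,(1+T^2|\beta|)^{n/2}}.$$

*Proof.* (a) The matrix is the product of the Fourier matrix $\bigl(e(v\cdot w/q)\bigr)$, of norm $q^{n/2}$, and $\sum_ke(-kN/q)D_k$. Here $D_k$ is the permutation matrix of multiplication by $k\in(\mathbb Z/q)^\times$.

Decompose this unitary representation of $(\mathbb Z/q)^\times$ into characters $\chi$. The norm of the second factor is at most $\max_\chi|\mathcal G_\chi(N)|$, where $\mathcal G_\chi(m)=\sum_k\chi(k)e(-km/q)$. Parseval gives $\sum_{m\bmod q}|\mathcal G_\chi(m)|^2=q\varphi(q)$. The function $|\mathcal G_\chi|$ is constant on the orbit of $N$ under the units, and this orbit has $\varphi(q/(q,N))\ge\varphi(q)/(q,N)$ elements. Hence $|\mathcal G_\chi(N)|^2\le q\,(q,N)$.

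(b) Write $v=qv_1+v_0$ and $w=qw_1+w_0$, with $v_0,w_0\in[0,q)^n$ and $v_1,w_1\in[-M,M]^n$, where $M=2T/q$. Put $\lambda=\beta q^2$. Then
$$e(\beta\,v\cdot w)=e(\lambda\,v_1\cdot w_1)\;e\bigl(\beta(qv_1\cdot w_0+qv_0\cdot w_1+v_0\cdot w_0)\bigr).$$
The last factor is a smooth function of the bounded variables $v_0/q$, $w_0/q$, $v_1/M$, $w_1/M$. Its derivatives of order $k$ are $O_k((1+qT|\beta|)^k)$. Multiply it by a fixed cutoff and expand in a Fourier series. This separates $v$ from $w$ at a cost of $O((1+qT|\beta|)^C)$.

What remains is the tensor product of the matrix in (a) with $n$ copies of the matrix $\bigl(e(\lambda jk)\bigr)_{|j|,|k|\le M}$. For $\lambda\neq0$, split the range of $j$ into $O(1+|\lambda|M)$ intervals of length at most $1/(2|\lambda|)$. On each, the points $\lambda j$ are $|\lambda|$-separated modulo one. The large sieve inequality then bounds the squared norm of the last matrix by
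$$O\bigl((1+|\lambda|M)(M+|\lambda|^{-1})\bigr).$$
Combined with the trivial bound $O(M)$, this shows that its norm is
$$O\bigl(M(1+|\lambda|M)(1+|\lambda|M^2)^{-1/2}\bigr).$$
Finally, $|\lambda|M\asymp qT|\beta|$, $|\lambda|M^2\asymp T^2|\beta|$ and $\|\alpha\|_2\|\alpha'\|_2\ll T^n$. Multiplying the bounds gives (b). ∎

For the rest of this section assume $r\ge2$, so that $n\ge4$. The kernel of $J$ modulo $q$ has at most $|\det J|$ elements. So part (a) gives $\mathfrak s_q(N)\ll q^{-3/2}(q,N)^{1/2}$. Grouping terms by the value of $(q,N)$ gives
$$\sum_{q\ge Q}q^{-3/2}(q,N)^{1/2}\ll d(N)\,Q^{-1/2},\tag{6.1}$$
where $d(N)\ll_\epsilon N^\epsilon$ is the number of divisors. Thus $\mathfrak S_{a,b}(N)$ converges absolutely and is $O(d(N))$.

**Proposition 6.2.** *There is $\kappa_3>0$ with the following property. Let $\Phi=\phi(x)\psi(y)$ be supported in an $R$-box, with $\|\phi\|_{C^1},\|\psi\|_{C^1}\le R$. Put $P=\sqrt N$. Then*
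$$\sum_{\omega(x,y)=N}a(x)b(y)\,\Phi\Bigl(\frac xP,\frac yP\Bigr)=h\operatorname{vol}\mathcal M\cdot\mathfrak S_{a,b}(N)\,N^{h-1}\int\Phi\,d\mu+O(R^CN^{h-1-\kappa_3}).$$

*Proof.* We use the delta symbol of Duke, Friedlander and Iwaniec in the form given by Marmon and Vishe [MV, Prop. 1.2 and Lemma 2.2]. For $m\in\mathbb Z$ and any $\theta,K>0$,
$$\mathbf 1_{m=0}=\sum_{q\le P}c_q(m)\int_{|\beta|<(qP)^{-1+\theta}}\pi_q(\beta)\,e(\beta m)\,d\beta+O_{\theta,K}(P^{-K}).$$
The weights do not depend on $m$, and they satisfy
$$\pi_q(\beta)\ll1,\qquad \pi_q(\beta)=1+O\bigl((1+P^2|\beta|)^4q/P\bigr).$$
Up to a negligible error, our sum is therefore $\sum_q\int\pi_q(\beta)S(q,\beta)\,d\beta$, where
$$S(q,\beta)=\sum_{x,y}a(x)b(y)\,\Phi\Bigl(\frac xP,\frac yP\Bigr)\,c_q(\omega(x,y)-N)\,e\bigl(\beta(\omega(x,y)-N)\bigr).$$
Let $Q=N^\delta$ with $0<\delta<1/4$. The *major arcs* are the range $q\le Q$, $|\beta|\le Q/N$. The rest are the *minor arcs*.

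*Minor arcs.* Sum first over the last $h-n$ coordinates of $x$ and of $y$. Then apply Lemma 6.1(b) with $v=\bar x$, $w=J\bar y$ and $T=R^CP$. Since $qT|\beta|\le R^CN^\theta$, we get
$$S(q,\beta)\ll R^CN^{h+C\theta}\,q^{-3/2}(q,N)^{1/2}\,(1+N|\beta|)^{-2}.$$
By (6.1), the minor arcs contribute $O\bigl(R^CN^{h-1+C\theta}d(N)Q^{-1/2}\bigr)$.

*Major arcs.* Put $I(t)=\int\Phi(z)\,e(t(A(z)-1))\,dz$. For $|t|\le Q$ the integrand is $(QR)^C$-tame. Corollary 5.2 and the estimate for $\pi_q$ give
$$\pi_q(\beta)S(q,\beta)=N^h\Bigl(\mathfrak s_q(N)\,I(N\beta)+O\bigl((QR)^CP^{-\kappa_2}\bigr)\Bigr),$$
where we assume $\kappa_2\le1$. So the major arcs contribute
$$N^{h-1}\Bigl(\sum_{q\le Q}\mathfrak s_q(N)\int_{-Q}^QI(t)\,dt+O\bigl((QR)^CP^{-\kappa_2}\bigr)\Bigr).$$

Since $\Phi$ is a product, Plancherel's theorem in the variables $\bar x,\bar y$ gives $I(t)\ll R^C(1+|t|)^{-n/2}$. Completing the sum and the integral therefore costs $O(R^CN^{h-1}d(N)Q^{-1/2})$. By Fourier inversion, $\int_{\mathbb R}I$ is the density at $1$ of the pushforward of $\Phi\,dz$ under $A$. This density is $h\operatorname{vol}\mathcal M\int\Phi\,d\mu$.

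Choose $\delta$ small in terms of $\kappa_2$, and then $\theta$ small in terms of $\delta$. ∎

## 7. Proofs of Theorems C and A

**Proof of Theorem C(1).** Let $N$ be large and $R=N^\eta$, with $\eta>0$ small. By Lemma 4.1(a) and (b), there is a sum $\Psi$ of at most $R^C$ product functions such that
$$|1-\Psi|\le R^{-1}+\mathbf 1_{H>R}\quad\text{on }\mathcal M^1.$$
Each summand satisfies the hypotheses of Proposition 6.2 with $R^C$ in place of $R$. That proposition and Lemma 4.1(c) give
$$\mathcal N_{a,b}(N)=h\operatorname{vol}\mathcal M\cdot\mathfrak S_{a,b}(N)N^{h-1}+O\Bigl(\frac{d(N)N^{h-1}+\mathcal N_{1,1}(N)}R+R^CN^{h-1-\kappa_3}\Bigr).$$
Taking $a=b=1$ shows that $\mathcal N_{1,1}(N)\ll d(N)N^{h-1}$. Substituting this back proves the claim. ∎

**Proof of Theorem C(2).** Let $R=L^\eta$. Take $\vartheta\in C_c^1(1/4,2)$ with $0\le\vartheta\le1$ and $|\vartheta'|\le R$. Apply Corollary 5.2, with $q=1$ and $P=\sqrt L$, to each function $\chi_i\,\vartheta(A)$. With Lemma 4.1(c), for $\eta$ small, this gives
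$$\sum_N\vartheta(N/L)\,\mathcal N_{a,b}(N)=\langle a\rangle\langle b\rangle L^h\int\vartheta(A)\,dz+O\Bigl(\frac{L^h+\sum_N\vartheta(N/L)\,\mathcal N_{1,1}(N)}R\Bigr).$$
The case $a=b=1$ shows that the error is $O(L^h/R)$.

Choose $\vartheta$ equal to $\mathbf 1_{(1/2,1]}$ outside two intervals of length $O(1/R)$. The contribution of those intervals is $O(L^h/R)$, again by the case $a=b=1$. Sum dyadically and use Lemma 5.3. ∎

From now on $\Gamma$ is again the original group.

**Removing the weights.** Suppose $r\ge2$, and consider the surfaces whose automorphism group is larger than the generic one. The boxes of Lemma 4.1(a) lie in $GL_2^+(\mathbb R)$-translates of one compact subset of $\widetilde{\mathcal M}$. So, in each box, these surfaces lie on boundedly many fixed subspaces $V'\times V'$ with $V'\ne V$.

On such a subspace, $\omega(x,y)=N$ is a nontrivial polynomial equation in at most $2h-2$ variables. It has $O(R^CN^{h-3/2})$ integer solutions in the dilated box. By Lemma 4.1(c), with $R=N^\eta$, there are $O(N^{h-1-\kappa})$ such surfaces in total. So the weighted and unweighted counts agree up to a constant factor and an admissible error.

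**Proof of Theorem A.** A multicurve type is realized by finitely many cylinder diagrams with given heights. For each diagram, the saddle connection lengths and twists range over a convex set. Hence the indicator of a type is a finite sum of indicators of $\Gamma$-orbits of leaves. We apply Theorem C(1) to the indicators of the two types. Since $\mathfrak S_{a,b}$ is bilinear, it remains to compute it when $a$ and $b$ are indicators of single orbits of leaves.

On these orbits, $\bar x\in\Gamma v_0$ and $\bar y\in\Gamma w_0$ for some $v_0,w_0\in W$. Both vectors are nonzero, since the area is positive. The function $b_m$ is $\Gamma$-invariant, is supported on the image of $\Gamma w_0$, and has mean $\langle b\rangle$. These properties determine it, and likewise for $a_m$. Using $\sum_{q\mid m}c_q(k)=m\mathbf 1_{m\mid k}$, we get
$$\mathfrak S_{a,b}(N)=\langle a\rangle\langle b\rangle\lim_{m=k!,\ k\to\infty}m\;\mathbb P\bigl(\omega(v,w)\equiv N\bmod m\bigr).\tag{7.1}$$
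Here $v$ and $w$ are independent and uniformly distributed on $\bar\Gamma v_0$ and $\bar\Gamma w_0$.

By (F3), there is a finite set of primes $\Sigma$ such that
$$\bar\Gamma=\bar\Gamma_\Sigma\times\prod_{\ell\notin\Sigma}Sp(W\otimes\mathbb Z_\ell),$$
with $\bar\Gamma_\Sigma$ open in $\prod_{\ell\in\Sigma}Sp(W\otimes\mathbb Z_\ell)$. Enlarge $\Sigma$ so that, outside it, $\omega$ is unimodular and $v_0,w_0$ are primitive. The limit in (7.1) factors accordingly.

For $\ell\notin\Sigma$, the vectors $v,w$ are uniform among primitive vectors. So $\omega(v,w)$ is distributed like one coordinate of a uniform primitive vector in $\mathbb Z_\ell^n$. Its density at $N$ is
$$\frac{1-\mathbf 1_{\ell\mid N}\,\ell^{1-n}}{1-\ell^{-n}}.\tag{7.2}$$

Put $\mathbb Z_\Sigma=\prod_{\ell\in\Sigma}\mathbb Z_\ell$ and $W_\Sigma=W\otimes\mathbb Z_\Sigma$. The orbit map of a symplectic group at a nonzero vector is a submersion. So $\bar\Gamma_\Sigma w_0$ is compact and open, and is a union of cosets of some $m_0W_\Sigma$. Its invariant measure is the normalized restriction of additive Haar measure.

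The law of $\omega(v,w)$ in $\mathbb Z_\Sigma$ is therefore invariant under translation by the open ideal $\omega(v,m_0W_\Sigma)$, which is the same for all $v$ in the orbit. So this law has a density $\varrho(N)$ that is periodic in $N$. If a surface of area $N$ lies on the given leaves, then $N$ is in the support of the law, and $\varrho(N)>0$.

Thus $\mathfrak S_{a,b}(N)$ equals $\prod_{\ell\mid N}(1-\ell^{1-n})$ times the periodic function
$$\langle a\rangle\langle b\rangle\,\varrho(N)\prod_{\ell\notin\Sigma}(1-\ell^{-n})^{-1}\prod_{\ell\in\Sigma,\ \ell\mid N}(1-\ell^{1-n})^{-1}.$$
By Lemma 5.3, $\langle a\rangle\langle b\rangle>0$. Summing over the finitely many pairs of orbits proves the theorem. ∎

## 8. Meanders: proof of Corollary B

A meander corresponds to a square-tiled sphere with one horizontal band, one vertical band and a chosen oriented vertical side of a square [DGZZ1, §2]. Crossings correspond to squares, and bigons to poles. So $M_p(N)$ is $4N$ times the weighted number of such spheres with $2N$ squares and $p$ poles.

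For $p\ge5$, every stratum involved has at least six singularities of odd order, hence rank at least two. The stratum $\mathcal Q(1^{p-4},-1^p)$ has $h=n=2p-6$. The others have smaller dimension and contribute $O(N^{2p-7+\epsilon})$ by Theorem C. It remains to evaluate (7.1) for $\mathcal Q(1^{p-4},-1^p)$.

*The lattice.* The double cover $\hat X$ is hyperelliptic, branched at all $2p-4$ singularities. Its homology is generated by the doubles of arcs joining branch points, so $V_{\mathbb Z}=2H^1(\hat X,\mathbb Z)$. Write $x=2v$ and $y=2w$. The area is $2N$ exactly when $v$ and $w$ have intersection number $N$.

The group $H^1(\hat X,\mathbb Z/2)$ consists of the even subsets $I$ of the branch set, modulo complement. The intersection pairing is $|I\cap I'|\bmod2$.

*The monodromy.* The stratum is a $\mathbb C^*$-bundle over the moduli space of configurations of its zeros and poles. So $\Gamma$ realizes all permutations of the zeros and all permutations of the poles. By A'Campo [AC], its image also contains the level-two congruence subgroup of $Sp_n(\mathbb Z)$. Hence $\bar\Gamma$ is transitive on the primitive vectors in each class modulo $2$.

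*The one-band leaves.* A surface with one horizontal band is a cylinder of height one bounded by two plane trees. The vertex set $I$ of one tree consists of $i$ zeros and $i+2$ poles, for some $i$. The class $w$ is dual to a lift of the core curve. It reduces to $I$ modulo $2$, and it is primitive.

Label the singularities. There are $(2i)!$ such plane trees with vertex set $I$. Each has $2i+1$ edges, and so has $\sim k^{2i}/(2i)!$ integer metrics of total length $k$. The number of surfaces with a given $I$ and circumference $2k$ is therefore asymptotic to
$$k^{2i}\cdot k^{2(p-4-i)}\cdot2k,$$
which does not depend on $I$. By Theorem C(2) with $a=1$, the weights $\langle b\rangle$ in (7.1) thus make $I$ uniform among the $\binom{2p-4}{p-2}$ subsets having two more poles than zeros. The same holds, independently, for the subset $I'$ attached to $v$.

*The local factors.* Given $I$ and $I'$, the intersection number of $v$ and $w$ is uniform on $|I\cap I'|+2\mathbb Z_2$. Its $2$-adic density at $N$ is therefore
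$$1+(-1)^N\,\mathbb E\,(-1)^{|I\cap I'|}=1+(-1)^N\varepsilon_p.$$
For the last equality, let the exponent of $s$ record the number of poles minus the number of zeros in $I$, and let $t$ do the same for $I'$. The factors at odd primes are given by (7.2).

This proves the stated formula with some constant in place of $C_p$. The product of the local factors has mean value one over $N$, so comparison with (1.2) shows that the constant is $C_p$. ∎
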